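\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newcommand{\nnpar}[1]{\bigbreak\noindent{\scshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\newcommand{\an}{\mathrm{an}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}_{f}}
\newcommand{\OO}{\mathcal{O}}
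\newcommand{\Fl}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}

\title{Hirzebruch--Mumford proportionality\\ at the finite places and\\
heights of Hecke correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
We prove a proportionality principle for the local arithmetic
intersection numbers of a Shimura variety at a finite place. For
metrics that factor through the Hodge--Tate period map, these numbers
are those of the flag variety multiplied by the volume. The Shimura
variety may be non-compact or of exceptional type, and there is no
condition on the prime. We deduce that the change of the Faltings
height of a special subvariety of a Siegel variety under a Hecke
translation is a sum of local terms on the flag variety. For the
Hodge--Tate metrics, we obtain a closed formula, in terms of Schubert
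varieties, for the height of any Hecke correspondence relative to that
of the diagonal. The height of the diagonal itself is not determined.
\end{abstract}

\tableofcontents

\section{Introduction}

\nnpar{Background.}
The Chern numbers of automorphic bundles on a Shimura variety are
proportional to those of its compact dual. This is due to
F.~Hirzebruch \cite{Hi} in the compact case and to D.~Mumford
\cite{Mu} in general. Arithmetic analogues, in which logarithmic
derivatives of $L$-functions appear, were put forward by K.~K\"ohler
\cite{Ko} and by V.~Maillot and D.~R\"ossler \cite{MR}. For
non-compact varieties, the numbers in question were defined by
J.I.~Burgos Gil, J.~Kramer and U.~K\"uhn \cite{BKK}, \cite{BKK2}.
Arithmetic volumes have since been studied in several families, for
instance by F.~H\"ormann \cite{Ho}, by J.H.~Bruinier and B.~Howard
\cite{BH}, and by Z.~Guo \cite{Gu}. T.~Feng, Z.~Yun and W.~Zhang
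\cite{FYZ} treat the analogous problem for shtukas.

The application given in \cite[\S7.8]{BKK} is the Faltings height of
the Hecke correspondences on the square of the modular curve, which
was found independently by P.~Autissier \cite{Au}. It enters the
arithmetic Siegel--Weil formula of R.~Chen and B.~Zhu \cite{CZ}. In
higher dimension, J.~Kieffer \cite{Ki} gave upper bounds for the
heights of modular equations in the PEL case. For points, the effect
of isogenies on the Faltings height was computed by Y.~Nakkajima and
Y.~Taguchi \cite{NT} for CM elliptic curves, and was studied on
average by P.~Autissier \cite{Au2} for abelian varieties.

\nnpar{Motivation.}
An arithmetic intersection number is a sum over the places of a number
field. At an archimedean place, proportionality holds for the Chern
forms themselves, because the Shimura variety is locally modelled on
the compact dual. Our aim is to prove a statement of the same
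precision at the finite places. There, the Borel embedding is replaced
by the Hodge--Tate period map $\pi$, which goes from the tower of
Shimura varieties of $p$-power level to a flag variety $\Fl$. This map
exists at no finite level, so the projection formula does not apply to
it. We show that it nevertheless behaves like a finite morphism.

\nnpar{Results.}
Let $\overline{S}$ be a toroidal compactification, with boundary $D$,
of a Shimura variety of dimension $d$, and put
\begin{displaymath}
v=(K_{\overline{S}}+D)^{d}/(-K_{\Fl})^{d}.
\end{displaymath}
Let $\phi_{1},\dots,\phi_{d}$ be model metrics on homogeneous line
bundles on $\Fl$ over $\mathbb{C}_{p}$, and let $f$ be a model
function. Our main result, theorem \ref{thm:shimura}, says that their
inverse images by $\pi$ are model metrics at a finite level and that
\begin{displaymath}
\int_{\overline{S}}\pi^{*}f\;c_{1}(\pi^{*}\phi_{1})\cdots
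c_{1}(\pi^{*}\phi_{d})
=v\int_{\Fl}f\;c_{1}(\phi_{1})\cdots c_{1}(\phi_{d}).
\end{displaymath}
The same holds on the projective bundles of automorphic vector
bundles, where the case $f=1$ is Mumford's theorem. No integral model
of the Shimura variety and no moduli interpretation is needed.

\nnpar{Applications.}
On a Siegel variety, the metric that defines the Faltings height
factors through $\pi$ at every prime. Hence the change in the
normalized Faltings height of a special subvariety under a Hecke
translation is a sum of energies on the flag variety (corollary
\ref{cor:faltings}). In particular, it depends only on $p$-adic group
data. On the modular curve we recover in this way the term in $\log p$
of the formula of \cite{Au}, \cite{BKK} for $T_{p}$.

On an arbitrary Shimura variety we use the inverse image of the
standard metric of $\Fl$. Norms of this kind were introduced into the
theory of heights by J.~Pila, A.~Shankar and J.~Tsimerman \cite{PST}.
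Let $p_{1},p_{2}$ be the projections of the Hecke correspondence of an
element $\gamma$. Theorem \ref{thm:hecke} states that, for
$0\le a\le d+1$,
\begin{displaymath}
\frac{(p_{2}^{*}\overline{L})^{a}(p_{1}^{*}\overline{L})^{d+1-a}
-(p_{1}^{*}\overline{L})^{d+1}}{(p_{1}^{*}L)^{d}}
=\sum_{\ell(w)<a}\frac{\deg\Fl_{w}\,\deg\Fl^{w}}{\deg\Fl}\,
\langle w\varpi,\lambda(\gamma)\rangle .
\end{displaymath}
Here $\Fl_{w}$ and $\Fl^{w}$ are opposite Schubert varieties, $\varpi$
is the weight of $L$, and $\lambda(\gamma)$ is the sum of the local
Cartan projections of $\gamma$.

\nnpar{Scope.}
These results fall short of the global conjectures of \cite{Ko} and
\cite{MR}. They compute differences of arithmetic intersection
numbers. They do not evaluate the arithmetic volume, which is where
the $L$-functions are expected.

\nnpar{Outline of the paper.}
Chapter 1 recalls model metrics and shows how to concentrate a
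Monge--Amp\`ere measure on prescribed points. In chapter 2 we prove
proportionality for an abstract period map. Such a map has a
reduction, which gives it a non-negative local degree at each Shilov
point, and the result of chapter 1 forces this degree to be constant.
Chapter 3 specializes to Shimura varieties, and chapter 4 contains the
applications to heights.

\section{Background results on non-archimedean metrics}

We write $C=\mathbb{C}_{p}$, with $|p|=1/p$, and $k$ for its residue
field. In this chapter and the next, a variety is a normal projective
$C$-scheme of pure dimension $n$. We use Berkovich analytifications.

\subsection{Model metrics}

\nnpar{Notations.}
A \emph{model} of a variety $Y$ is a flat projective $\OO_{C}$-scheme
$\mathcal{Y}$ with generic fiber $Y$ and \emph{reduced} special fiber.
Metrics are written additively, $\phi=-\log\|\cdot\|$. If
$s_{0},\dots,s_{r}$ generate a line bundle, then $\log\max|s_{j}|$
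denotes the metric for which $\max\|s_{j}\|=1$. A metric is a
\emph{model metric} if a positive multiple of it is defined by a line
bundle on a model. It is \emph{semipositive} if this line bundle is
nef on the special fiber. A \emph{model function} is a model metric on
the trivial bundle.

We will use the following standard facts; see \cite{CL}, \cite{GM},
\cite{BE}, and, for the inequality in (iv), \cite[\S2]{YZ}.

\begin{proposition}\label{prop:facts}
\begin{enumerate}[(i)]
\item
Every formal model of $Y$ is dominated by a model. Consider a finite
covering of $Y^{\an}$ by strictly affinoid domains, and finitely many
metrics that have the form $\log\max|s_{j}|$ on each domain. Then there
is a model on which the domains are inverse images of open subsets of
the special fiber and the metrics are defined by line bundles. A
section of norm at most $1$ on such a domain extends to the
corresponding formal open set. It vanishes on the special fiber if its
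norm is everywhere less than $1$.
\item
The generic point of a component $E$ of $\mathcal{Y}_{k}$ is the
reduction of a unique point $y_{E}\in Y^{\an}$, called a \emph{Shilov
point}. It has value group $|C^{\times}|$ and residue field $k(E)$.
Shilov points are dense in $Y^{\an}$, and model functions are
uniformly dense in the continuous functions.
\item
If $\phi_{i}$ is defined by a line bundle $\mathcal{L}_{i}$ on
$\mathcal{Y}$ extending $L_{i}$, the measure
\begin{displaymath}
c_{1}(\phi_{1})\cdots c_{1}(\phi_{n})
=\sum_{E}(\mathcal{L}_{1}\cdots\mathcal{L}_{n}\cdot E)\,\delta_{y_{E}}
\end{displaymath}
does not depend on the model. It is multilinear, has total mass
$L_{1}\cdots L_{n}$, and satisfies the projection formula.
\item
The form $\int f\,c_{1}(f')\,c_{1}(\phi_{2})\cdots c_{1}(\phi_{n})$ on
model functions $f,f'$ is symmetric. It is negative semidefinite if
the $\phi_{i}$ are semipositive.\hfill$\square$
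\end{enumerate}
\end{proposition}

\nnpar{The energy.}
For semipositive model metrics $\phi,\psi$ on the same line bundle,
put
\begin{displaymath}
\En(\phi,\psi)=\frac{1}{n+1}\sum_{j=0}^{n}\int(\phi-\psi)\,
c_{1}(\phi)^{j}c_{1}(\psi)^{n-j}.
\end{displaymath}
This is a cocycle, and it is non-decreasing in $\phi$. By (iv), the
terms of the sum do not increase with $j$. Therefore
\begin{equation}\label{eq:concave}
\En(\phi,\psi)\le\int(\phi-\psi)\,c_{1}(\psi)^{n}.
\end{equation}

\begin{definition}\label{def:energy}
For continuous metrics $\phi,\phi'$ on an ample line bundle, we put
\begin{displaymath}
\En(\phi,\phi')=\sup_{\psi\le\phi}\En(\psi,\psi_{0})
-\sup_{\psi\le\phi'}\En(\psi,\psi_{0}),
\end{displaymath}
where $\psi$ runs over the semipositive model metrics and $\psi_{0}$
is any one of them. This agrees with the previous definition when both
apply.
\end{definition}

\subsection{Concentration of mass}

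\nnpar{A Fujita approximation.}
Let $E$ be an integral projective $k$-scheme of dimension $n$. A
non-zero finite dimensional subspace $R\subset k(E)$ generates a line
bundle on a birational model of $E$. We denote its top
self-intersection number by $[R]$, and we put $[0]=0$. The next lemma
is a variant of results of \cite{KK} and \cite{LM}, and we follow
their method.

\begin{lemma}\label{lem:fujita}
Let $R_{j}\subset k(E)$, $j\ge1$, be finite dimensional subspaces with
$R_{i}R_{j}\subset R_{i+j}$. Assume one of the following:
\begin{enumerate}[(a)]
\item
there is a Cartier divisor $N$ with $R_{j}\subset H^{0}(E,jN)$ for all
$j$;
\item
every element of $k(E)$ is a quotient of two elements of some $R_{j}$.
\end{enumerate}
Then, as $j$ runs through the factorials,
\begin{displaymath}
\liminf\,[R_{j}]/j^{n}\ \ge\ n!\,\limsup\,(\dim R_{j})/j^{n}.
\end{displaymath}
\end{lemma}
\begin{proof}
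Let $\nu:k(E)^{\times}\to\ZZ^{n}$ be the valuation of a flag at a
smooth point. The set $\Gamma_{j}=\nu(R_{j}\setminus\{0\})$ has
$\dim R_{j}$ elements. Let $\Lambda$ be the group generated by all the
sets $\Gamma_{j}-\Gamma_{j}$, and $\Delta$ the closed convex hull of
all the sets $\Gamma_{j}/j$. Then $\Gamma_{j}$ lies in $j\Delta$ and in
a single coset of $\Lambda$. In case (a), $\Delta$ is bounded
\cite[\S1]{LM}. In case (b), $\Lambda=\ZZ^{n}$.

If $\Lambda$ has rank less than $n$, we are in case (a). Then
$\#\Gamma_{j}=O(j^{n-1})$ and there is nothing to prove. Otherwise
$\Delta$ has non-empty interior, and we normalize the volume by
$\Lambda$. We have $\limsup\#\Gamma_{j}/j^{n}\le\vol\Delta$: this
follows by counting lattice points if $\Delta$ is bounded, and
$\vol\Delta=\infty$ if it is not.

Along the factorials, $\vol(\conv\Gamma_{j})/j^{n}$ increases to
$\vol\Delta$, and $\Gamma_{j}-\Gamma_{j}$ eventually generates
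$\Lambda$. Fix such a $j$. By Khovanskii's theorem \cite{Kh}, the
$l$-fold sum of $\Gamma_{j}$ has $(\vol(\conv\Gamma_{j})+o(1))\,l^{n}$
elements. This number is at most $\dim R_{j}^{l}$, and $R_{j}^{l}$
consists of sections of the $l$-th power of the nef line bundle
generated by $R_{j}$. Asymptotic Riemann--Roch gives
$[R_{j}]\ge n!\vol(\conv\Gamma_{j})$.
\end{proof}

\nnpar{Concentration.}
The two parts of the next proposition are approximate versions of the
solution of the Monge--Amp\`ere equation for a Dirac mass and of the
orthogonality property (see \cite{BFJ}, \cite{BGM}). In this form they
do not require the continuity of envelopes.

\begin{proposition}\label{prop:conc}
Let $Y$ be an integral variety and $A$ an ample line bundle, both
defined over $\overline{\QQ}_{p}$. Let $\varepsilon>0$.
\begin{enumerate}[(i)]
\item
For every Shilov point $y$ there is a semipositive model metric $\psi$
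on $A$ such that $c_{1}(\psi)^{n}$ has mass at least
$A^{n}-\varepsilon$ at $y$.
\item
For every continuous metric $\phi$ on $A$ there is a semipositive
model metric $\psi\le\phi$ with
$\int(\phi-\psi)\,c_{1}(\psi)^{n}\le\varepsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (ii) we may assume by approximation that $\phi$ is a model metric.
In (i) let $\phi$ be any model metric. Passing to a multiple, we assume
that $A$ is very ample and that $\phi$ is defined by a line bundle
$\mathcal{A}$ on a model $\mathcal{Y}$. In (i) we arrange that $y$ is a
Shilov point of $\mathcal{Y}$ and put $\Xi=\{y\}$. In (ii) we let $\Xi$
be the set of all Shilov points of $\mathcal{Y}$.

Normalized blow-ups of finitely generated open ideals are cofinal
among the models, and a small change of the generators does not change
such an ideal. So we may assume that $\mathcal{Y}$, $\mathcal{A}$ and
the components of $\mathcal{Y}_{k}$ come from a finite extension of
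$\QQ_{p}$. Over this discretely valued field, the unit ball of the
norm $\max_{y\in\Xi}\|s(y)\|$ on $H^{0}(Y,jA)$ is a lattice. Let
$s_{0},\dots,s_{r}$ be a basis of it. Since the special fiber is
reduced, the reductions of the $s_{i}$ are linearly independent in
$\prod_{y_{E}\in\Xi}k(E)$; here we have fixed a generator of
$\mathcal{A}$ at the generic point of each $E$. Let
$R_{j,E}\subset k(E)$ be the span of their $E$-components. Then
\begin{equation}\label{eq:dimsum}
\sum_{y_{E}\in\Xi}\dim R_{j,E}\ge h^{0}(Y,jA),\qquad
R_{i,E}R_{j,E}\subset R_{i+j,E}.
\end{equation}
In (ii), the $s_{i}$ extend to $\mathcal{Y}$, so condition (a) of
lemma \ref{lem:fujita} holds. In (i), condition (b) holds. Indeed, a
rational function of absolute value $1$ at $y$ is a quotient of two
sections of some $jA$, and these can be scaled to have norm $1$ at
$y$.

Consider the semipositive model metric
$\psi_{j}=j^{-1}\log\max|s_{i}|$. Suppose that $R_{j,E}\ne0$. Then
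$\psi_{j}=\phi$ at $y_{E}$. Moreover, on a model where $j\psi_{j}$ is
defined, the corresponding line bundle is generated by $R_{j,E}$ along
the component of $y_{E}$. So $c_{1}(\psi_{j})^{n}$ has mass
$[R_{j,E}]/j^{n}$ at $y_{E}$. By \eqref{eq:dimsum} and lemma
\ref{lem:fujita}, the mass of the set
$\{y\in\Xi\mid\psi_{j}=\phi\text{ at }y\}$ tends to the total mass
$A^{n}$ along the factorials. This proves (i).

In (ii), we have $\psi_{1}\le\psi_{j}\le\phi$ everywhere. Thus
$\phi-\psi_{j}$ is uniformly bounded and vanishes outside a set whose
mass tends to $0$.
\end{proof}

\section{Abstract period maps}

\subsection{Definition and reduction}

\nnpar{Towers.}
Let $W=W_{0}\leftarrow W_{1}\leftarrow\cdots$ be finite surjective
morphisms of varieties of dimension $n$. We assume that each of them
has the same degree over all components of its target, and we denote
by $d_{i}$ the degree of $W_{i}\to W$. The space
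$W_{\infty}=\varprojlim W_{i}^{\an}$ is compact and surjects onto each
$W_{i}^{\an}$. For $x=(x_{i})\in W_{\infty}$, let $\mathcal{H}(x)$ be
the completion of $\bigcup_{i}\mathcal{H}(x_{i})$.

A \emph{model metric on the tower} is a model metric on some $W_{i}$.
For such metrics we put $\int_{W}=d_{i}^{-1}\int_{W_{i}^{\an}}$, which
does not depend on $i$, and we normalize the energy $\En_{W}$ in the
same way.

Let $L$ be a line bundle on $W$ with an auxiliary continuous metric. A
family of vectors $\sigma(x)\in L\otimes\mathcal{H}(x)$,
$x\in W_{\infty}$, is called \emph{approximable} if the following
holds. For every $x$ and every $\varepsilon>0$, there are an index $i$,
a neighborhood $V$ of $x_{i}$, and an analytic section $\sigma'$ of $L$
on $V$, such that $\|\sigma-\sigma'\|<\varepsilon$ at all points of
$W_{\infty}$ above $V$.

\begin{definition}\label{def:period}
Let $Y$ be an integral variety of dimension $n$. Let $\mathcal{P}$ be a
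collection of line bundles on $Y$ that is stable under tensor products
and duals and contains an ample one. We assume that these are defined
over $\overline{\QQ}_{p}$. Suppose that a line bundle $L$ on $W$ is
assigned to each $\check{L}\in\mathcal{P}$, compatibly with tensor
products. A \emph{period map} $\pi:W_{\infty}\to Y$ consists of points
$\pi(x)\in Y(\mathcal{H}(x))$ and isomorphisms
\begin{displaymath}
\pi(x)^{*}\check{L}\cong L\otimes\mathcal{H}(x)\qquad
(x\in W_{\infty},\ \check{L}\in\mathcal{P}),
\end{displaymath}
compatible with tensor products, such that $\pi^{*}s$ is approximable
for every $s\in H^{0}(Y,\check{L})$.
\end{definition}

A metric $\phi$ on $\check{L}$ then induces a metric $\pi^{*}\phi$ on
$L$ over $W_{\infty}$. From now on, all line bundles on $Y$ belong to
$\mathcal{P}$. We only use models of $Y$ that carry an ample line
bundle with generic fiber in $\mathcal{P}$. These are cofinal, as one
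sees by blowing up open ideals on the closure of $Y$ in a projective
space and normalizing.

\nnpar{Reduction of a period map.}
The gluing of approximations used in the next proof goes back to
P.~Scholze \cite[chapter IV]{Sc}.

\begin{proposition}\label{prop:red}
Let $\phi_{1},\dots,\phi_{t}$ be metrics defined by line bundles
$\mathcal{L}_{1},\dots,\mathcal{L}_{t}$ on a model $\mathcal{Y}$. For
every large $i$, there are a model $\mathcal{W}$ of $W_{i}$ and a
morphism $\widetilde{\pi}:\mathcal{W}_{k}\to\mathcal{Y}_{k}$ with the
following properties.
\begin{enumerate}[(i)]
\item
Each $\pi^{*}\phi_{a}$ is defined by a line bundle on $\mathcal{W}$
whose restriction to $\mathcal{W}_{k}$ is
$\widetilde{\pi}^{*}\mathcal{L}_{a}$.
\item
For all $x\in W_{\infty}$, we have
$\red(\pi(x))=\widetilde{\pi}(\red(x_{i}))$.
\end{enumerate}
In particular, $\pi^{*}$ sends model metrics to model metrics on the
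tower and preserves semipositivity.
\end{proposition}
\begin{proof}
Writing each $\mathcal{L}_{a}$ as a difference, we may assume that all
of them are very ample. Choose sections $s_{aj}$ of $\mathcal{L}_{a}$
that embed $\mathcal{Y}$ into $\prod_{a}\PP^{r_{a}}_{\OO_{C}}$. Then
$\phi_{a}=\log\max_{j}|s_{aj}|$.

For each $a$, the $\pi^{*}s_{aj}$ are approximable and have no common
zero. As $W_{\infty}$ is compact, for large $i$ there are a finite
covering of $W_{i}^{\an}$ by strictly affinoid domains $V_{\alpha}$ and
sections $s^{\alpha}_{aj}$ on $V_{\alpha}$ such that
\begin{equation}\label{eq:approx}
\|\pi^{*}s_{aj}-s_{aj}^{\alpha}\|_{\pi^{*}\phi_{a}}<1
\quad\text{at all points above }V_{\alpha}.
\end{equation}
By the ultrametric inequality,
$\pi^{*}\phi_{a}=\log\max_{j}|s^{\alpha}_{aj}|$ above $V_{\alpha}$.
Proposition \ref{prop:facts} (i) provides a model $\mathcal{W}$ adapted
to the $V_{\alpha}$ and line bundles $\mathcal{L}'_{a}$ defining these
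metrics.

The $s^{\alpha}_{aj}$ extend to local generating sections of
$\mathcal{L}'_{a}$. By \eqref{eq:approx}, the differences
$s^{\alpha}_{aj}-s^{\beta}_{aj}$ have norm less than $1$. So the
reductions glue to global sections $\widetilde{s}_{aj}$ that generate
$\mathcal{L}'_{a}$ on $\mathcal{W}_{k}$. They define a morphism
$\widetilde{\pi}:\mathcal{W}_{k}\to\prod_{a}\PP^{r_{a}}_{k}$.

Let $Q$ be a multihomogeneous polynomial over $\OO_{C}$. By
\eqref{eq:approx}, $Q(s)$ has norm less than $1$ at $\pi(x)$ if and
only if $Q(s^{\alpha})$ has norm less than $1$ at $x_{i}$. Applied to
the equations of $\mathcal{Y}$, this shows that $\widetilde{\pi}$
factors through $\mathcal{Y}_{k}$, whence (i). Applied to arbitrary
$Q$, it gives (ii).
\end{proof}

\subsection{The proportionality theorem}

\nnpar{Model metrics.}
\begin{theorem}\label{thm:abstract}
Let $\pi:W_{\infty}\to Y$ be a period map, $\check{A}\in\mathcal{P}$ an
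ample line bundle, and $v=A^{n}/\check{A}^{n}$. For all model metrics
$\phi_{1},\dots,\phi_{n}$ and every model function $f$ on $Y$, we have
\begin{equation}\label{eq:main}
\int_{W}\pi^{*}f\;c_{1}(\pi^{*}\phi_{1})\cdots c_{1}(\pi^{*}\phi_{n})
=v\int_{Y}f\;c_{1}(\phi_{1})\cdots c_{1}(\phi_{n}).
\end{equation}
If $v>0$, the image of $\pi$ contains every Shilov point.
\end{theorem}
\begin{proof}
We first attach a local degree to each Shilov point. By multilinearity,
we may assume that the $\phi_{a}$ are defined by line bundles on a
model $\mathcal{Y}$. Let $\phi_{0}$ be defined by an ample line bundle
on $\mathcal{Y}$. We apply proposition \ref{prop:red} to
$\phi_{0},\dots,\phi_{n}$, with $i$ so large that $\pi^{*}f$ comes from
$W_{i}$. For a component $E$ of $\mathcal{Y}_{k}$, put
\begin{displaymath}
m(y_{E})=d_{i}^{-1}\sum_{E'}[k(E'):k(E)]\ \ge 0,
\end{displaymath}
where $E'$ runs over the components of $\mathcal{W}_{k}$ that dominate
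$E$.

If $E'$ dominates $E$, every point of $W_{\infty}$ above the Shilov
point of $E'$ is sent to $y_{E}$, by propositions \ref{prop:red} (ii)
and \ref{prop:facts} (ii). Any other component of $\mathcal{W}_{k}$ has
an image of dimension less than $n$, and so carries no mass. The
projection formula for $\widetilde{\pi}$ now yields
\begin{equation}\label{eq:weighted}
\int_{W}\pi^{*}f\;c_{1}(\pi^{*}\phi_{1})\cdots c_{1}(\pi^{*}\phi_{n})
=\int_{Y}m\,f\;c_{1}(\phi_{1})\cdots c_{1}(\phi_{n}).
\end{equation}
The same formula holds with every $\phi_{a}$ replaced by $\phi_{0}$.
Going up the tower does not change $m$, so it holds for all model
functions $f$.

The measure $c_{1}(\phi_{0})^{n}$ charges every Shilov point of
$\mathcal{Y}$, and model functions are dense. Hence the formula for
$\phi_{0}$ determines $m$ on these points. It follows that $m$ depends
neither on $\mathcal{W}$ nor on $\phi_{1},\dots,\phi_{n}$, and that it
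is unchanged when $\mathcal{Y}$ is replaced by a dominating model. We
obtain a single function $m\ge0$ on the set of all Shilov points, for
which \eqref{eq:weighted} holds for all model metrics.

It remains to prove that $m=v$. Taking $f=1$, we find that
\begin{equation}\label{eq:mean}
\int_{Y}m\,c_{1}(\psi)^{n}=A^{n}=v\int_{Y}c_{1}(\psi)^{n}
\end{equation}
for every model metric $\psi$ on $\check{A}$. Let $y$ be a Shilov
point, and choose $\psi$ as in proposition \ref{prop:conc} (i). Since
$m\ge0$, we get $m(y)(\check{A}^{n}-\varepsilon)\le v\check{A}^{n}$.
Thus $m\le v$ everywhere. Then \eqref{eq:mean} forces $m=v$ on the
support of $c_{1}(\psi)^{n}$, which contains $y$ when
$\varepsilon<\check{A}^{n}$. This proves \eqref{eq:main}. Finally,
$m(y)>0$ implies that $y$ lies in the image of $\pi$.
\end{proof}

\nnpar{Continuous metrics.}
The Faltings metric descends to a metric on the flag variety which is
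continuous but not a model metric. The next result covers this case.
It assumes positivity only on the tower.

\begin{theorem}\label{thm:energy}
Let $\phi,\phi'$ be continuous metrics on an ample
$\check{L}\in\mathcal{P}$ such that $\pi^{*}\phi$ and $\pi^{*}\phi'$
are semipositive model metrics on the tower. Then
\begin{displaymath}
\En_{W}(\pi^{*}\phi,\pi^{*}\phi')=v\,\En(\phi,\phi').
\end{displaymath}
\end{theorem}
\begin{proof}
By the cocycle relation, we may assume that $\phi'=\psi_{0}$ is a
semipositive model metric. For any semipositive model metric
$\psi\le\phi$, theorem \ref{thm:abstract} gives
\begin{displaymath}
\En_{W}(\pi^{*}\phi,\pi^{*}\psi_{0})
=v\,\En(\psi,\psi_{0})+\En_{W}(\pi^{*}\phi,\pi^{*}\psi).
\end{displaymath}
The last term is non-negative, and we must show that it can be made
arbitrarily small. Take $\psi$ as in proposition \ref{prop:conc} (ii),
and a model function $f$ with $0\le f-(\phi-\psi)\le\varepsilon$. By
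\eqref{eq:concave} and theorem \ref{thm:abstract},
\begin{displaymath}
\En_{W}(\pi^{*}\phi,\pi^{*}\psi)
\le\int_{W}\pi^{*}f\;c_{1}(\pi^{*}\psi)^{n}
=v\int_{Y}f\,c_{1}(\psi)^{n}\le v\,(1+\check{L}^{n})\,\varepsilon .
\qedhere
\end{displaymath}
\end{proof}

\section{Proportionality for Shimura varieties}

\subsection{The Hodge--Tate period map}

\nnpar{Notations.}
Let $(G,X)$ be a Shimura datum and $d=\dim X$. We make the customary
assumption that the center of $G$ has the same split rank over $\QQ$
and over $\RR$; it holds for all adjoint data. Fix a number field
$F\subset\mathbb{C}$ which splits $G$ and over which a Hodge
cocharacter $\mu$ is defined. Let $M$ be the centralizer of $\mu$. Let
$P$ be the parabolic subgroup with Levi factor $M$ that is opposite to
the stabilizer of the Hodge filtration, and put $\Fl=G_{F}/P$.

Let $K=\prod K_{p}\subset G(\Af)$ be a neat compact open subgroup and
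$S_{K}$ the canonical model over $F$. Let $\overline{S}_{K}$ be a
smooth projective toroidal compactification, with normal crossing
boundary $D$. It carries the canonical extension $\mathcal{M}$ of the
automorphic $M$-torsor (see \cite{Ha}, \cite{Mi}).

Let $Z$ be a smooth, projective, geometrically connected $M$-variety
with an ample equivariant line bundle. We put
\begin{displaymath}
W=\mathcal{M}\times^{M}Z,\qquad Y=G\times^{P}Z .
\end{displaymath}
Both have dimension $n=d+\dim Z$. An equivariant line bundle on $Z$
gives line bundles $L$ on $W$ and $\check{L}$ on $Y$. When $Z$ is a
point, $L$ is an automorphic line bundle on $\overline{S}_{K}$ and
$\check{L}$ is a homogeneous line bundle on $\Fl$. For instance,
$K_{\overline{S}_{K}}+D$ corresponds to $-K_{\Fl}$.

\nnpar{The period map.}
Fix a prime $p$, an embedding $\iota:F\to C$, and a generator of
$\ZZ_{p}(1)$, and extend scalars by $\iota$. For an open subgroup
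$U\subset K_{p}$, let $\overline{S}_{K^{p}U}$ be the normalization of
$\overline{S}_{K}$ in $S_{K^{p}U}$.

The following theorem was proved for data of Hodge type in \cite{Sc},
\cite{CS}, \cite{PS}. In general, it rests on the logarithmic
Riemann--Hilbert correspondence of \cite{DLLZ}; see \cite[\S4.4]{BP}
and \cite[\S4]{RC}.

\begin{theorem}\label{thm:HT}
There are a $K_{p}$-equivariant morphism of diamonds
$\pi:\varprojlim_{U}\overline{S}_{K^{p}U}\to\Fl$ and an equivariant
isomorphism between the inverse image of $\mathcal{M}$ and the inverse
image by $\pi$ of the homogeneous $M$-torsor on $\Fl$. Away from the
boundary, these data are functorial in the Shimura datum and in the
level. They are equivariant under $G(\Af)$, with
$\pi(x\gamma)=\gamma_{p}^{-1}\pi(x)$.\hfill$\square$
\end{theorem}

Choose a decreasing cofinal sequence of open normal subgroups
$U_{i}\subset K_{p}$ with $U_{0}=K_{p}$, and let $W_{i}$ be the inverse
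image of $W$ over $\overline{S}_{K^{p}U_{i}}$. The theorem gives a
morphism from $\varprojlim W_{i}$ to $Y$, again denoted by $\pi$, and
isomorphisms $\pi^{*}\check{L}\cong L$.

\begin{lemma}\label{lem:isperiod}
These data form a period map in the sense of definition
\ref{def:period}.
\end{lemma}
\begin{proof}
Let $x\in W_{\infty}$, and let $C'$ be a completed algebraic closure of
$\mathcal{H}(x)$. We obtain a point of $Y(C')$ and isomorphisms of
fibers over $C'$. They are invariant under the Galois group of
$\mathcal{H}(x)$, hence defined over $\mathcal{H}(x)$ by the theorem of
Ax--Sen--Tate.

Let $s$ be a section of $\check{L}$. The local rings of the points
$x_{i}$ have dense image in $\mathcal{H}(x)$. So there is a local
section $\sigma'$ at a finite level with
$\|\pi^{*}s-\sigma'\|<\varepsilon$ at $x$. The left-hand side is a
continuous function, as one checks on an affinoid perfectoid covering.
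The inequality therefore holds on a neighborhood of $x$ in
$W_{\infty}$, and such a neighborhood contains the inverse image of a
neighborhood at a finite level.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:shimura}
Let $v_{K}=(K_{\overline{S}_{K}}+D)^{d}/(-K_{\Fl})^{d}>0$. For every
$p$, $\iota$ and $Z$, the map $\pi^{*}$ sends model metrics on
$\check{L}$ to model metrics on the tower and preserves
semipositivity. For all model metrics $\phi_{1},\dots,\phi_{n}$ and
every model function $f$ on $Y$, we have
\begin{displaymath}
\int_{W}\pi^{*}f\;c_{1}(\pi^{*}\phi_{1})\cdots c_{1}(\pi^{*}\phi_{n})
=v_{K}\int_{Y}f\;c_{1}(\phi_{1})\cdots c_{1}(\phi_{n}).
\end{displaymath}
Theorem \ref{thm:energy} holds with $v=v_{K}$, and the map
$W_{\infty}\to Y^{\an}$ is surjective.
\end{theorem}
\begin{proof}
By lemma \ref{lem:isperiod}, the results of chapter 2 apply, with some
constant $v$. To identify it, take $f=1$, take $d$ of the line bundles
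equal to $-K_{\Fl}$, and let the others come from an ample line bundle
on $Z$. We obtain
\begin{displaymath}
(K_{\overline{S}_{K}}+D)^{d}\deg Z=v\,(-K_{\Fl})^{d}\deg Z .
\end{displaymath}
Hence $v=v_{K}$, which is positive because $K_{\overline{S}_{K}}+D$ is
nef and big. The image of the continuous map $\pi$ is compact and
contains the Shilov points, so it is all of $Y^{\an}$.
\end{proof}

\begin{remark}
Let $Z$ be a product of projective spaces of representations of $M$.
The case $f=1$ then says that the Segre numbers, and hence the Chern
numbers, of automorphic vector bundles are $v_{K}$ times those on
$\Fl$. This is Mumford's theorem; the usual sign $(-1)^{d}$ is absent
because $P$ is the opposite parabolic subgroup. For general $f$, we
obtain the same proportionality for the local terms that measure a
change of the lattices in these bundles.
\end{remark}

\begin{remark}
The period map can be restricted to a subvariety of $W$ not contained
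in the boundary, and composed with an equivariant morphism $Y\to Y'$.
Theorem \ref{thm:abstract} applies as soon as the dimensions agree.
Examples are any curve in a Hilbert modular variety, with $Y'$ a factor
$\PP^{1}$ of $\Fl$, and the projectivized Hodge bundle over any
$g$-dimensional subvariety of the Siegel variety of genus $g$, with
$Y'=\PP^{2g-1}$.
\end{remark}

\section{Application to heights}

\subsection{Heights of special subvarieties}

\nnpar{Arithmetic intersection numbers.}
From now on, $Z$ is a point. We fix an automorphic line bundle $L$ such
that $\check{L}$ is ample and the center of $G$ acts trivially on it,
for example $K_{\overline{S}_{K}}+D$. At each archimedean place, we
equip $L$ with an invariant metric. It is good along $D$ \cite{Mu}, and
it is preserved by the Hecke operators.

For each prime $p$ and each $\iota:F\to C$, we choose a metric on $L$
that is a model metric on the tower. We assume that, for almost all
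$p$, these metrics come from one integral model. We denote the
resulting object by $\overline{L}$.

We use the arithmetic intersection numbers of \cite[\S7.7]{BKK} and
\cite{BKK2}, divided by $[F:\QQ]$. If one metric at $\iota$ is changed
by a model function $f$, such a number changes by
\begin{equation}\label{eq:change}
\frac{1}{[F:\QQ]}\int f\;c_{1}(\phi_{1})\cdots c_{1}(\phi_{d}),
\end{equation}
where the $\phi_{a}$ are the metrics at $\iota$ of the other factors.
This rule also serves to extend the definition to model metrics on the
tower. Apart from it, we only need the projection formula.

For $\gamma\in G(\Af)$, put $K_{\gamma}=K\cap\gamma K\gamma^{-1}$. The
Hecke correspondence $T_{\gamma}$ consists of the maps
$p_{1},p_{2}:S_{K_{\gamma}}\to S_{K}$ given by $x\mapsto x$ and
$x\mapsto x\gamma$. We always choose cone decompositions for which the
maps under consideration extend. Then $p_{1}^{*}L$ and $p_{2}^{*}L$ are
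canonically isomorphic \cite{Ha}.

\begin{definition}\label{def:adapted}
We say that $\overline{L}$ is \emph{of period type at $p$} if, for
every $\iota$, its metric is semipositive and equal to
$\pi^{*}\phi_{\iota}$ for a continuous metric $\phi_{\iota}$ on
$\check{L}$. We say that $\overline{L}$ is \emph{adapted to $\gamma$}
if, at every prime $p$ at which it is not of period type, we have
$\gamma_{p}\in K_{p}$ and the isomorphism $p_{1}^{*}L\cong p_{2}^{*}L$
is an isometry.
\end{definition}

The last two conditions hold automatically for almost all $p$. Since
$\pi$ is surjective, $\phi_{\iota}$ is unique and $K_{p}$-invariant. We
write $\gamma_{p}\phi$ for the metric
$u\mapsto\|\gamma_{p}^{-1}u\|_{\phi}$. By theorem \ref{thm:HT},
\begin{equation}\label{eq:translate}
p_{1}^{*}\pi^{*}\phi_{\iota}=\pi^{*}\phi_{\iota},\qquad
p_{2}^{*}\pi^{*}\phi_{\iota}=\pi^{*}(\gamma_{p}\phi_{\iota}).
\end{equation}
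These identities extend to the boundary by continuity.

\nnpar{Hecke translates.}
Let $(H,X_{H})\subset(G,X)$ be a subdatum of dimension $e$ that
satisfies our assumption on the center. After enlarging $F$, we have an
inclusion $\Fl_{H}\subset\Fl$. For a small enough level on $H$, the
rule $x\mapsto x\gamma$ defines a map
$i_{\gamma}:\overline{S}_{H}\to\overline{S}_{K}$. The normalized height
of the resulting special cycle is
\begin{displaymath}
h(H,\gamma)=\frac{(i_{\gamma}^{*}\overline{L})^{e+1}}
{(e+1)\,(i_{\gamma}^{*}L)^{e}}.
\end{displaymath}

\begin{theorem}\label{thm:special}
If $\overline{L}$ is adapted to $\gamma$, then
\begin{displaymath}
h(H,\gamma)-h(H,1)=\frac{1}{[F:\QQ]}\sum_{p}\sum_{\iota}
\frac{\En_{\Fl_{H}}(\gamma_{p}\phi_{\iota},\phi_{\iota})}
{\check{L}^{e}\cdot\Fl_{H}},
\end{displaymath}
where $p$ runs over the primes with $\gamma_{p}\notin K_{p}$, and
$\En_{\Fl_{H}}$ is the energy of the restrictions to $\Fl_{H}$.
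\end{theorem}
\begin{proof}
The objects $i_{\gamma}^{*}\overline{L}$ and $i_{1}^{*}\overline{L}$
have the same underlying line bundle and the same archimedean metrics.
By definition \ref{def:adapted} and \eqref{eq:translate}, they also
have the same metrics at $p$ if $\gamma_{p}\in K_{p}$. At the remaining
primes, both metrics are semipositive model metrics on the tower of
$H$. By functoriality, they are the inverse images of
$\gamma_{p}\phi_{\iota}|_{\Fl_{H}}$ and $\phi_{\iota}|_{\Fl_{H}}$ by
the period map of $H$.

Let $v$ be the constant of theorem \ref{thm:shimura} for $H$. By
\eqref{eq:change} and theorem \ref{thm:energy}, the embedding $\iota$
contributes
$(e+1)\,v\,\En_{\Fl_{H}}(\gamma_{p}\phi_{\iota},\phi_{\iota})/[F:\QQ]$
to the difference of the numerators. The claim follows, since
$(i_{\gamma}^{*}L)^{e}=v\,\check{L}^{e}\cdot\Fl_{H}$.
\end{proof}

\subsection{Faltings heights}

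Let $G=\GSp_{2g}$ and $K\subset G(\widehat{\ZZ})$, so that $\Fl$ is the
Lagrangian Grassmannian. Let $\omega$ be the Hodge line bundle. We
identify $L=K_{\overline{S}_{K}}+D$ with $\omega^{g+1}$ by the
Kodaira--Spencer map. The semi-abelian scheme of Faltings and Chai
\cite{FC} defines a model metric on $\omega$ at every prime, which we
call the Faltings metric. It is semipositive, because a power of
$\omega$ is globally generated on their compactification
\cite[chapter V]{FC}. With the Petersson metric at infinity, the height
attached to $\overline{L}$ is $g+1$ times the Faltings height.

\begin{proposition}\label{prop:faltings}
The Faltings metric is of period type at every prime $p$.
\end{proposition}
\begin{proof}
As automorphic bundles, $L$ and $\omega^{g+1}$ differ by a power of the
similitude character. The corresponding line bundle is trivialized by
the polarization, and the period of this trivialization has constant
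absolute value. So it suffices to treat $\omega$, which corresponds to
$\OO(1)$.

Let $u$ be the difference between the Faltings metric and the inverse
image of some model metric on $\OO(1)$. It is a continuous function on
$W_{\infty}$. The map $\pi:W_{\infty}\to\Fl^{\an}$ is a continuous
surjection of compact Hausdorff spaces. Hence it is enough to show that
$u$ is constant on its fibers.

Let $x$ be a point of the tower with values in a complete algebraically
closed extension $C'$ of $C$. It determines a semi-abelian scheme over
$\OO_{C'}$. Let $\mathcal{B}$ be the $p$-divisible group of its Raynaud
extension. The Faltings metric at $x$ is given by the lattice
$\Lie\mathcal{B}$. The level structure identifies $T_{p}\mathcal{B}$
with a direct summand of $\ZZ_{p}^{2g}$, of corank $r$ say, and
$\pi(x)$ is the subspace
\begin{displaymath}
\Lie\mathcal{B}\otimes C'\subset T_{p}\mathcal{B}\otimes C'
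\subset C'^{\,2g}
\end{displaymath}
(see \cite[\S III.3]{Sc} and, at the boundary, \cite[\S1]{PS}).

By \cite[theorem B]{SW}, the functor that sends a $p$-divisible group
over $\OO_{C'}$ to its Tate module, together with this subspace, is an
equivalence of categories. The pair $(\ZZ_{p}^{2g},\pi(x))$ corresponds
to $\mathcal{B}\times(\QQ_{p}/\ZZ_{p})^{r}$. It therefore determines
the lattice $\Lie\mathcal{B}$ inside $\pi(x)$, and so it determines
$u(x)$. Finally, two points of $W_{\infty}$ with the same image in
$\Fl^{\an}$ give the same point of $\Fl(C')$ over a suitable common
extension $C'$.
\end{proof}

Let $\phi_{p}$ be the resulting continuous metric on
$\check{L}=-K_{\Fl}$. The Faltings metric is adapted to every $\gamma$,
and theorem \ref{thm:special} becomes the following statement.

\begin{corollary}\label{cor:faltings}
For every subdatum $(H,X_{H})$ of the Siegel datum and every
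$\gamma\in\GSp_{2g}(\Af)$, the normalized Faltings heights satisfy
\begin{displaymath}
h_{\mathrm{Fal}}(H,\gamma)-h_{\mathrm{Fal}}(H,1)
=\frac{1}{(g+1)[F:\QQ]}\sum_{p}\sum_{\iota}
\frac{\En_{\Fl_{H}}(\gamma_{p}\phi_{p},\phi_{p})}
{\check{L}^{e}\cdot\Fl_{H}}.
\end{displaymath}
The term of $\iota$ depends only on $\gamma_{p}$, on the subgroup
$H_{\QQ_{p}}\subset\GSp_{2g}$, and on the conjugacy class of
$\iota(\mu)$.\hfill$\square$
\end{corollary}

Applying theorem \ref{thm:special} to the diagonal of $H$ in
$G\times G$, we obtain in the same way the Faltings heights of the
Hecke correspondences of any Shimura variety of Hodge type, relative to
that of the diagonal.

\begin{example}
As a check, let $g=1$, and regard $\phi_{p}$ as a metric on $\OO(1)$.
The measure of the Faltings metric is carried by points of ordinary
reduction, whose periods are rational. By theorem \ref{thm:shimura} and
the symmetry in proposition \ref{prop:facts} (iv), $\phi_{p}$ is the
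potential of the $\GL_{2}(\ZZ_{p})$-invariant probability measure on
$\PP^{1}(\QQ_{p})$.

For the correspondence $T_{p}$, we compare the invariant measures of
two adjacent vertices of the Bruhat--Tits tree. The difference of their
potentials has slope $\theta=(p-1)/(p+1)$ on the edge between them. It
has slope $\theta/p^{j}$ on each of the $2p^{j}$ edges at distance
$j\ge1$ from that edge. Its Dirichlet integral is
\begin{displaymath}
\theta^{2}\Big(1+2\sum_{j\ge1}p^{-j}\Big)\log p=\theta\log p .
\end{displaymath}
Put $\overline{\omega}_{i}=p_{i}^{*}\overline{\omega}$. Since $\omega$
has degree $(p+1)/12$ on $T_{p}$, we find
$(\overline{\omega}_{1}-\overline{\omega}_{2})^{2}
=-\frac{p-1}{12}\log p$, and therefore
\begin{displaymath}
(\overline{\omega}_{1}+\overline{\omega}_{2})^{2}
=4\Big((p+1)\,\overline{\omega}^{2}+\frac{p-1}{48}\log p\Big).
\end{displaymath}
This agrees with \cite{Au} and \cite[\S7.8]{BKK}.
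\end{example}

\subsection{Heights of Hecke correspondences}

\nnpar{Hodge--Tate metrics.}
We return to an arbitrary datum with $d\ge1$. Choose a split reductive
model $\mathcal{G}$ of $G_{F}$ over $\OO_{F}$, with a maximal torus and
a Borel subgroup $T\subset B\subset P$. Assume that
$K\subset\mathcal{G}(\widehat{\OO}_{F})$, which holds for all small
$K$. The integral flag variety defines a semipositive $K_{p}$-invariant
model metric $\phi^{0}$ on $\check{L}$ at each $\iota$. We call
$\pi^{*}\phi^{0}$ the \emph{Hodge--Tate metric}.

Given $\gamma$, we start from any integral model of $L$ and replace its
metric by the Hodge--Tate metric at a finite set of primes. We take
this set so large that the two conditions on $\gamma$ in definition
\ref{def:adapted} hold outside it. The formulas below do not depend on
these choices.

\nnpar{Notations.}
Let $w$ run over the minimal representatives of the cosets of the Weyl
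group of $M$ in that of $G$. Let $\Fl_{w}$ and $\Fl^{w}$ be the
closures of the orbits of $wP$ under $B$ and under the opposite Borel
subgroup. They have dimension $\ell(w)$ and $d-\ell(w)$, respectively.
Degrees are taken with respect to $\check{L}$. Let $\varpi$ be the
dominant weight such that $T$ acts on the fiber of $\check{L}$ at $wP$
by $-w\varpi$.

At $\iota$, write $\gamma_{p}=k_{1}tk_{2}$ with
$k_{1},k_{2}\in\mathcal{G}(\OO_{C})$ and $t\in T(C)$. We do this in
such a way that the element $\lambda_{\iota}\in X_{*}(T)_{\RR}$ defined
by $\langle\chi,\lambda_{\iota}\rangle=-\log|\chi(t)|$ is dominant. We
put
\begin{displaymath}
\lambda(\gamma)=\frac{1}{[F:\QQ]}\sum_{p}\sum_{\iota}\lambda_{\iota}.
\end{displaymath}

The next lemma uses the degeneration of the diagonal of a flag variety
into products of Schubert varieties (see \cite{Br}).

\begin{lemma}\label{lem:schubert}
For $0\le j\le d$, we have
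\begin{displaymath}
\int_{\Fl}(\gamma_{p}\phi^{0}-\phi^{0})\,
c_{1}(\gamma_{p}\phi^{0})^{j}c_{1}(\phi^{0})^{d-j}
=\sum_{\ell(w)=j}\deg\Fl_{w}\,\deg\Fl^{w}\,
\langle w\varpi,\lambda_{\iota}\rangle .
\end{displaymath}
\end{lemma}
\begin{proof}
As $\mathcal{G}(\OO_{C})$ fixes $\phi^{0}$, we may replace $\gamma_{p}$
by $t$. The semipositive metric $t\phi^{0}$ varies continuously with
$\lambda_{\iota}$ in the uniform norm, so both sides are continuous in
$\lambda_{\iota}$. We may thus assume that $|\alpha(t)|<1$ for all
positive roots $\alpha$. Both metrics are defined on the closure
$\mathcal{Y}$ of $\{(y,t^{-1}y)\}$ in the square of the integral flag
variety.

The standard affine chart around $wP$ has integral coordinates
$z_{\alpha}$, on which $T$ acts through certain roots $\alpha$. In this
chart, $\Fl_{w}$ is given by $z_{\alpha}=0$ for $\alpha<0$, and
$\Fl^{w}$ by $z_{\alpha}=0$ for $\alpha>0$. Let $y_{w}$ be the monomial
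point with
\begin{displaymath}
|z_{\alpha}|=1\quad(\alpha<0),\qquad
|z_{\alpha}|=|\alpha(t)|\quad(\alpha>0).
\end{displaymath}
Then $(y_{w},t^{-1}y_{w})$ reduces to the generic point of
$\Fl^{w}\times\Fl_{w}$, which is therefore a component of
$\mathcal{Y}_{k}$.

The sum of the classes of these products is the class of the diagonal.
By flatness, the cycle $\mathcal{Y}_{k}$ has the same degree as the
diagonal. Hence there are no other components, and each one has
multiplicity one. Consequently, the measure in the statement is
$\sum_{\ell(w)=j}\deg\Fl_{w}\deg\Fl^{w}\,\delta_{y_{w}}$.

On the chart, $\check{L}$ has an integral generator $\sigma$ with
$t^{-1}\cdot\sigma(y)=(w\varpi)(t)\,\sigma(t^{-1}y)$. It has norm $1$
at both $y_{w}$ and $t^{-1}y_{w}$. So $t\phi^{0}-\phi^{0}$ takes the
value $\langle w\varpi,\lambda_{\iota}\rangle$ at $y_{w}$.
\end{proof}

\begin{theorem}\label{thm:hecke}
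For the Hodge--Tate metrics, every $\gamma\in G(\Af)$ and
$0\le a\le d+1$, we have
\begin{displaymath}
\frac{(p_{2}^{*}\overline{L})^{a}(p_{1}^{*}\overline{L})^{d+1-a}
-(p_{1}^{*}\overline{L})^{d+1}}{(p_{1}^{*}L)^{d}}
=\sum_{\ell(w)<a}\frac{\deg\Fl_{w}\,\deg\Fl^{w}}{\deg\Fl}\,
\langle w\varpi,\lambda(\gamma)\rangle .
\end{displaymath}
\end{theorem}
\begin{proof}
We replace $p_{1}^{*}\overline{L}$ by $p_{2}^{*}\overline{L}$ in one
factor at a time. By \eqref{eq:change}, \eqref{eq:translate} and
theorem \ref{thm:shimura} at level $K_{\gamma}$, the numerator equals
\begin{displaymath}
\frac{v_{K_{\gamma}}}{[F:\QQ]}\sum_{p}\sum_{\iota}\sum_{j<a}
\int_{\Fl}(\gamma_{p}\phi^{0}-\phi^{0})\,
c_{1}(\gamma_{p}\phi^{0})^{j}c_{1}(\phi^{0})^{d-j}.
\end{displaymath}
The denominator equals $v_{K_{\gamma}}\deg\Fl$. We conclude by lemma
\ref{lem:schubert}.
\end{proof}

\nnpar{The height of a Hecke correspondence.}
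We put
\begin{displaymath}
h(T_{\gamma})=\frac{(p_{1}^{*}\overline{L}+p_{2}^{*}\overline{L})^{d+1}}
{(d+1)\,(p_{1}^{*}L+p_{2}^{*}L)^{d}}.
\end{displaymath}

\begin{corollary}\label{cor:hecke}
With $b_{w}=\sum_{a>\ell(w)}\binom{d+1}{a}$, we have
\begin{displaymath}
h(T_{\gamma})-h(T_{1})=\frac{1}{2^{d}(d+1)}\sum_{w}b_{w}\,
\frac{\deg\Fl_{w}\,\deg\Fl^{w}}{\deg\Fl}\,
\langle w\varpi,\lambda(\gamma)\rangle .
\end{displaymath}
Moreover,
\begin{displaymath}
\frac{1-2^{-d}}{d}\,\langle\varpi,\lambda(\gamma)\rangle
\le h(T_{\gamma})-h(T_{1})\le\langle\varpi,\lambda(\gamma)\rangle .
\end{displaymath}
In particular, no Hecke correspondence has smaller height than the
diagonal.
\end{corollary}
\begin{proof}
Let $\kappa_{a}$ be the number computed in theorem \ref{thm:hecke}.
Then
\begin{displaymath}
h(T_{\gamma})-h(T_{1})
=\frac{1}{2^{d}(d+1)}\sum_{a}\binom{d+1}{a}\kappa_{a},
\end{displaymath}
which is the first formula. We have $\kappa_{0}=0$ and
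$\kappa_{1}=\langle\varpi,\lambda(\gamma)\rangle$. We also have
$\kappa_{d+1}=0$, because $p_{1}$ and $p_{2}$ have the same degree.

Give each maximal chain $w_{0}<\dots<w_{d}$ in the Bruhat order the
product of its Chevalley coefficients as a weight. By Chevalley's
formula, $\kappa_{j+1}-\kappa_{j}$ is the weighted mean of
$\langle w_{j}\varpi,\lambda(\gamma)\rangle$ over all chains. This
quantity does not increase along a chain, since $\varpi$ and
$\lambda(\gamma)$ are dominant. Thus $\kappa_{a}$ is concave in $a$,
and for $1\le a\le d+1$ we obtain
\begin{displaymath}
\frac{d+1-a}{d}\,\kappa_{1}\le\kappa_{a}\le a\,\kappa_{1}.
\end{displaymath}
Summing over $a$ gives the two inequalities.
\end{proof}

\begin{example}
Let $S_{K}$ be a quotient of the exceptional tube domain, of dimension
$27$, attached to an adjoint $\QQ$-form of $E_{7}$. Take
$L=K_{\overline{S}_{K}}+D$, so that $\varpi=18\,\varpi_{7}$. Let $p$ be
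a large prime and $T_{\gamma}$ the minuscule Hecke correspondence at
$p$. Then $\langle w\varpi,\lambda(\gamma)\rangle$ equals $27\log p$
for $w=1$, and $9\log p$ for $1\le\ell(w)\le9$. Hence the number in
theorem \ref{thm:hecke} is $9(a+2)\log p$ for $1\le a\le10$.
\end{example}

\end{document}
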